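# The Lasserre hierarchy has the phase transition of the nuclear norm in low-rank matrix recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a single, stronger convex relaxation can recover a low-rank matrix from fewer Gaussian measurements than the nuclear norm does. For the Lasserre (sum-of-squares) hierarchy of the factored problem the answer is no: every fixed level has the phase transition of the nuclear norm, at every rank. For ranks up to a small power of the dimension, this remains true when the exact singular values are added as constraints. The threshold is then $r(n_1+n_2)+r(\sqrt{n_1}+\sqrt{n_2})^2$, three times the degrees of freedom for square matrices. The proof constructs pseudoexpectations that satisfy inhomogeneous random quadratic equations exactly. For fixed rank and condition number, we also show that two stages of the convex relaxation of Bi, Pan and Sun succeed strictly below this threshold, and that below it a second solution can be hidden from all polynomial tests of small linear degree.

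## 1 Introduction

Let $\overline X\in\mathbb R^{n_1\times n_2}$ be an unknown matrix of rank $r$, observed through $b=\mathcal A\overline X:=(\langle A_i,\overline X\rangle)_{i\le m}$. Its reconstruction is modeled as
$$\min\{\operatorname{rank}(X):\ \mathcal AX=b,\ X\in\Omega\},\tag{1}$$
where the convex set $\Omega$ records any known structure. The usual convex relaxation [21] is
$$v_*:=\min\{\|X\|_*:\ \mathcal AX=b\}.\tag{2}$$
With Gaussian measurements, (1) identifies $\overline X$ as soon as $m>r(n_1+n_2-r)$ [7]. Problem (2) has a phase transition at a larger value $m_{\rm nuc}$ [1, 6, 16]. For small rank, $m_{\rm nuc}$ is asymptotic to
$$m^*:=r(n_1+n_2)+r(\sqrt{n_1}+\sqrt{n_2})^2 .$$

To improve on (2), Bi, Pan and Sun [4] reformulate (1) with a complementarity constraint and solve a sequence of nuclear semi-norm problems. Their experiments find the correct rank with far fewer measurements than (2) needs. Their theory, however, assumes a condition under which (2) is already exact for noiseless data.

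This leaves a basic question. Do several stages achieve something that one better relaxation cannot? The canonical candidate for such a relaxation is the Lasserre hierarchy [14]. Its first level is (2), its fixed levels are semidefinite programs of polynomial size, and its higher levels give strong guarantees for tensor completion [3, 19].

### 1.1 Our main contribution

We determine the recovery threshold of every fixed level.

- At every rank, each fixed level has the threshold $m_{\rm nuc}$ (Theorem 4.2).
- If the rank and the condition number are at most a small power of the dimension, the hierarchy cannot identify $\overline X$ below $m^*$ even when it is given all singular values (Theorem 4.1). This is the main result. It covers norm constraints, the complementarity formulation of [4], and density matrices.
- For fixed rank and condition number, two stages of the method of [4] succeed in a range of $m$ where every fixed level fails (Theorem 4.3).
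- In the same regime, a true second solution can be planted below $m^*$ so that no polynomial of degree $cn_1$ detects it (Theorem 4.4).

The main tool is Theorem 3.1, a lower bound for random quadratic systems with large linear terms.

### 1.2 Related works

Relaxations of the norm ball alone cannot improve on (2); see [20]. The Lasserre hierarchy also multiplies the measurement equations by arbitrary polynomials, and these products are the difficulty here.

Hsieh and Kothari [10] prove a degree-four lower bound for homogeneous random quadratic systems, with many more equations than we allow. Ghosh et al. [8] treat high degrees for planted affine planes by pseudocalibration. Liftings of degree-two solutions appear in [12, 15], and [12] already uses harmonic polynomials and sums over forests. Our system is planted, and the sharp constant forces linear terms that are not small. Kunisky and Yu [13] study sum-of-squares proofs of linear-algebraic principles. Our auxiliary Theorem 2.1 is close in spirit to that work; what we need from it is control of the objective.

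Several ingredients are classical: the Fischer decomposition, the Koszul Laplacian, adding mass at infinity to a moment sequence, tree expansions of Legendre transforms, and loop counting in Wick expansions. Our starting point in Section 3 is a mean-field free energy in the sense of Plefka [18]. Hiding a solution near the edge of a spectrum is an idea of Bandeira, Kunisky and Wein [2].

That a second weighted stage can improve a threshold goes back to [11, 17]. Theorem 4.3 adapts this idea to the scheme of [4]. Experiments suggest that much larger gains are possible [4, 22].

### 1.3 Notation

Let $n=n_1\le n_2$ and $\nu=\sqrt{n_1}+\sqrt{n_2}$. Write $\overline X=\overline P\Sigma\overline Q^T$ for the thin SVD, with singular values $\sigma_1\ge\dots\ge\sigma_r>0$. Put $\kappa=\sigma_1/\sigma_r$ and $\overline W=\overline P\,\overline Q^T$. For matrices, $\|\cdot\|$ is the spectral norm. "Whp" means with probability tending to one.

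On polynomials we use the inner product $\langle p,g\rangle=p(\partial)g(0)$. Multiplication by $q$ is then adjoint to $q(\partial)$. For a form $p$ of degree $d$, we have $\sum_a\|\partial_ap\|^2=d\|p\|^2$, and $\|p\|/\sqrt{d!}$ is the Frobenius norm of its symmetric coefficient tensor. Given quadratic forms $q_i$, we call $p$ *harmonic* if $q_i(\partial)p=0$ for all $i$.

A *pseudoexpectation of level $D$* is a linear functional $L$ on polynomials of degree at most $2D$ with $L(1)=1$ and $L(p^2)\ge0$ for $\deg p\le D$. It *satisfies* $g=0$ if $L(gp)=0$ whenever $\deg(gp)\le2D$.

## 2 Moment relaxations for an equivalent reformulation

When $\overline X$ is the only feasible matrix of rank at most $r$, recovering it is equivalent to solving
$$\min\big\{\tfrac12(\|U\|_F^2+\|V\|_F^2):\ \mathcal A(UV^T)=b,\ U\in\mathbb R^{n_1\times r},\ V\in\mathbb R^{n_2\times r}\big\}.$$
Level $D$ of the hierarchy minimizes $\frac12L(\|U\|_F^2+\|V\|_F^2)$ over level-$D$ pseudoexpectations satisfying $\mathcal A(UV^T)=b$. Denote its value by $v_D$ and its estimate by $X_L:=L(UV^T)$.

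For $\|W\|\le1$, the quadratic form $\frac12(\|U\|_F^2+\|V\|_F^2)-\langle W,UV^T\rangle$ is nonnegative. Hence
$$\|X_L\|_*\le\tfrac12L(\|U\|_F^2+\|V\|_F^2),\qquad v_*\le v_D\le\|\overline X\|_*.\tag{3}$$
We say that level $D$ *succeeds* if $v_D=\|\overline X\|_*$ and every optimal $L$ has $X_L=\overline X$. By (3), this holds whenever $\overline X$ is the unique solution of (2). We say that it *fails* if $v_D<\|\overline X\|_*$. In that case no nearly optimal $L$ has $X_L=\overline X$.

**Lemma 2.1.** Let $q_i(z)=z^TS_iz$ with $S_i$ symmetric. Let $\mathcal G=(\langle S_i,S_l\rangle)_{i,l}$, and let $\Xi$ be the matrix with entries $\Xi_{(i,a),(l,c)}=(S_lS_i)_{ac}$. Suppose that $\theta:=2\lambda_{\min}(\mathcal G)-4d\|\Xi\|>0$. Let $f=(f_i)$ be forms of degree $d$ that are *compatible*, meaning $q_l(\partial)f_i=q_i(\partial)f_l$ for all $i,l$. Then there are forms $u=(u_j)$ of degree $d$ with
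$$q_i(\partial)\sum_jq_ju_j=f_i\ \text{ for all } i,\qquad \|u\|\le\|f\|/\theta .$$

**Proof.** The map $(Tu)_i=q_i(\partial)\sum_lq_lu_l$ takes values in the space of compatible families. The product rule gives
$$\langle u,Tu\rangle=\sum_{i,l}\langle q_l(\partial)u_i,q_i(\partial)u_l\rangle+2\sum_{i,l}\mathcal G_{il}\langle u_i,u_l\rangle+4\sum_{i,l,a,c}(S_lS_i)_{ac}\langle\partial_au_i,\partial_cu_l\rangle .$$
For compatible $u$ the first sum is nonnegative, so $\langle u,Tu\rangle\ge\theta\|u\|^2$. Thus $T$ is invertible on that space, with inverse of norm at most $1/\theta$. □

**Lemma 2.2.** Let the linear functional $L$ satisfy equations $\mathcal Q_i=0$ with leading forms $q_i$, up to degree $2D$. Let $p\mapsto\hat p$ be a linear map that changes each harmonic form only by terms of lower degree. If $L(\hat p^2)\ge0$ for all harmonic $p$ of degree at most $D$, then $L(g^2)\ge0$ for all $g$ of degree at most $D$.

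**Proof.** By adjointness, every form is a harmonic form plus $\sum q_ig_i$. Induction on the degree gives $g=\hat p+\sum\mathcal Q_ig_i$ with $\deg g_i\le D-2$. Hence $L(g^2)=L(\hat p^2)$. □

These lemmas already settle the case of large rank.

**Theorem 2.1.** If $r\ge2D-1$, then $v_D=v_*$ for every operator $\mathcal A$.

**Proof.** Let $X$ solve (2). We construct $L$ satisfying $UV^T=X$, with objective arbitrarily close to $\|X\|_*$. Let $q_i$, for $i=(a,b)$, be the entries of $UV^T$. Here $\mathcal G=(r/2)I$ and $4\Xi$ is a permutation matrix. So Lemma 2.1 applies for $d<r$.

At level one, let the columns of $\binom UV$ be independent centered Gaussians with covariance
$$\frac1r\begin{pmatrix}(XX^T)^{1/2}&X\\X^T&(X^TX)^{1/2}\end{pmatrix}+\epsilon I .$$
The objective tends to $\|X\|_*$ as $\epsilon\downarrow0$. We extend $L$ one level at a time, keeping $L(p^2)>0$ for nonzero harmonic $p$.

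Write $L(p)=\langle p,\sum_tZ_t\rangle$ with $Z_t$ a form of degree $t$. The equations read $q_i(\partial)Z_{t+2}=X_iZ_t$. If they hold in lower degrees, the right sides are compatible. Lemma 2.1 therefore extends $L$ from degree $2j-2$ to degree $2j$, for $j\le D$.

The entries of $UV^T$ generate a radical ideal [5]. Its complex zero set is a finite union of orbits of $GL_{n_1}\times GL_r\times GL_{n_2}$, each containing a real point. So its real points are Zariski dense. A harmonic form vanishing at all of them lies in the ideal and is therefore zero. Choose a finite set $\mathcal Z$ of these real points on which no nonzero harmonic form of degree $j$ vanishes identically.

Now add to $L$ the functional $p\mapsto\tau\sum_{x\in\mathcal Z}p_{2j}(x)$, where $p_{2j}$ is the part of degree $2j$. This preserves the equations and all lower moments. For large $\tau$ it makes $L(p^2)$ positive definite on harmonic polynomials of degree at most $j$. Lemma 2.2 finishes the proof. □

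This construction says nothing about ranks below $2D-1$. It also uses large high-order moments, which a norm constraint may exclude. The next section removes both restrictions for Gaussian measurements of moderate rank.

## 3 A lifting approach to random quadratic equations

**Theorem 3.1.** For each $D$ there is $c_D>0$ with the following property. Let $M\le k^{1+c_D}$, and let $B\in\mathbb R^{M\times k}$ be deterministic with $\|B\|\le k^{c_D}$. Let $G_1,\dots,G_M\in\mathbb R^{k\times k}$ have independent $N(0,2/k^2)$ entries. Then whp as $k\to\infty$, uniformly in $B$, some pseudoexpectation of level $D$ satisfies
$$\|z\|^2=k,\qquad z^TG_iz=(Bz)_i\quad(1\le i\le M).\tag{4}$$

We may assume $D\ge2$. We specify $L$ through the Legendre transform of its cumulant generating function. Given a polynomial $\Phi$ with no terms of degree below three, put $\Gamma(w)=\frac12\|w\|^2+\Phi(w)$. Define a formal power series $F$ and a functional $L$ by
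$$h=\nabla\Gamma(w),\qquad F(h)=\langle h,w\rangle-\Gamma(w),\qquad L(p)=p(\partial)e^F\big|_{h=0}.\tag{5}$$
Then $\nabla F(h)=w$ and $\nabla^2F(h)=(I+H)^{-1}$, where $H=\nabla^2\Phi(w)$.

Consider equations $\mathcal Q_i=q_i-\operatorname{tr}S_i-\ell_i$, where $q_i(z)=z^TS_iz$ and $\ell_i(z)=\langle B_i,z\rangle$. We have $\mathcal Q_i(\partial)e^F=e^FR_i(w)$, with
$$R_i(w)=q_i(w)-\ell_i(w)+\sum_{s\ge1}(-1)^s\langle S_i,H^s\rangle.\tag{6}$$
So $L$ satisfies the equations up to degree $2D$ if no $R_i$ has a term of degree at most $2D-2$.

> **Algorithm 3.1 (A lifting approach)**
>
> **(S.0)** Put $S_0^\circ=I/\sqrt k$ and $S_i^\circ=(G_i+G_i^T)/2$. Find $E$ in their span with $\operatorname{tr}E=0$ and $\langle S_i^\circ,I+E\rangle=0$ for $i\ge1$. Substitute $(I+E)^{1/2}z$ for $z$. Then (4) becomes $\mathcal Q_0=\dots=\mathcal Q_M=0$, with $S_i=(I+E)^{1/2}S_i^\circ(I+E)^{1/2}$ and $B_0=0$.
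>
> **(S.1)** Set $\Phi:=\Phi^0:=\frac14\sum_jq_j^2-\frac12\sum_jq_j\ell_j$ and $d:=1$.
>
> **(S.2)** Let $f_i$ be the part of $R_i$ of degree $d$. Find $u$ by Lemma 2.1, and add $\sum_jq_ju_j$ to $\Phi$.
>
> **(S.3)** If $d<2D-2$, increase $d$ by one and go to (S.2). Otherwise return $L$ from (5).

Appendix B shows that the algorithm is well defined whp and that its output is positive. The polynomial $\Phi^0$ cancels the large terms of (6), so all later corrections have small coefficients. The remaining large correlations disappear when polynomials are expanded in the variable $w$ instead of $h$.

## 4 Theoretical guarantees and recovery thresholds

**Assumption 1.** The matrices $A_i$ have independent standard normal entries, $\overline X$ is deterministic, and $n\to\infty$ with $n_2\le C_0n$. The numbers $C_0$, $D$ and $\eta\in(0,1/4]$ are fixed.

The results of this section are proved in Appendix C.

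### 4.1 Phase transition of the hierarchy

Put $\varepsilon=c_0\eta\sigma_r/(r\kappa)$, where $c_0>0$ is a small absolute constant.

**Theorem 4.1.** There is $c_D'>0$, depending only on $D$, such that the following hold whp under Assumption 1 when $r\kappa\le n^{c_D'}$.

**(a)** If $m\ge(1+\eta)m^*$, then level $D$ succeeds.

**(b)** Let $m\le(1-\eta)m^*$ and fix $t\in[1-\eta/8,1]$. Then some pseudoexpectation $L$ of level $D$ satisfies
$$\mathcal A(UV^T)=b,\qquad U^TU=V^TV=\Sigma-(1-t)\varepsilon I,$$
and has $\|X_L-\overline X\|_F\ge\sqrt r\,\varepsilon$.

Taking $t=1-\eta/8$ gives $v_D\le\|\overline X\|_*-\eta r\varepsilon/8$, so level $D$ fails. Taking $t=1$ shows that knowledge of $\Sigma$ does not let the hierarchy identify $\overline X$.

Let $m_{\rm nuc}$ be the statistical dimension of the descent cone of $\|\cdot\|_*$ at $\overline X$.

**Theorem 4.2.** Let Assumption 1 hold, let $\kappa\le n^{c_D'/2}$, and let the rank be arbitrary. Whp, level $D$ succeeds if $m\ge(1+\eta)m_{\rm nuc}$ and fails if $m\le(1-\eta)m_{\rm nuc}$.

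**Remark 4.1.** **(a)** In Theorem 4.1(b) the matrices $U^TU$ and $V^TV$ are constant under $L$. Adding valid Frobenius or spectral bounds on the factors therefore changes nothing.

**(b)** For $t=1$, substitute $X=UV^T$ and $W=U\Sigma^{-1}V^T$. Modulo the equations,
$$WW^TW=W,\quad \|W\|_F^2=r,\quad XW^T=UU^T,\quad W^TX=VV^T,\quad\langle W,X\rangle=\operatorname{tr}\Sigma .$$
These identities express the complementarity constraint of [4]. All minors of $X$ of order $r+1$ also vanish. The substitution only halves the level, so the lower bound applies to these formulations.

**(c)** Theorem 4.1 holds for $\overline X\succeq0$ and $V=U$ with $m^*=3rn$. This includes density matrices, on which the nuclear norm is constant. In Appendix C, work with symmetric matrices, so that $\dim\mathcal T_0=r(n-r)$ and $\nu=\sqrt{2n}$. In Step 3 there, take $u_j=v_j'$ to be a unit combination of the $j$th top and $j$th bottom eigenvectors with Rayleigh quotient $\lambda$.

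### 4.2 Comparison with multi-stage convex relaxation

Let $\Omega\ni\overline X$ be compact and convex. Let $X^1$ minimize $\|X\|_*$ over the feasible set of (1). Let $W^1=\sum u_iv_i^T$, summed over the singular pairs of $X^1$ with singular value at least $\sigma_r/2$. Let $X^2$ minimize $\|X\|_*-\langle W^1,X\rangle$ over the same set. These are the first two stages of [4, Algorithm 3.1] with $\phi(t)=t$ and $\rho_1=2/\sigma_r$.

**Theorem 4.3.** Let Assumption 1 hold with $r$ and $\kappa$ fixed, and put $\eta_0=10^{-7}r^{-3}\kappa^{-2}$. If $m\ge(1-\eta_0)m^*$, then $X^2=\overline X$ whp.

Thus for $(1-\eta_0)m^*\le m\le(1-\eta_0/2)m^*$, two convex programs recover $\overline X$ while every fixed level fails. We have not optimized $\eta_0$.

### 4.3 A hidden second solution

**Theorem 4.4.** Let Assumption 1 hold with $r$ and $\kappa$ fixed and $m\le(1-\eta)m^*$. There are constants $c,C>0$ and a random operator $\mathcal A'$ with two properties.

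**(a)** Whp some $X'$ with the same singular values as $\overline X$ has $\mathcal A'X'=\mathcal A'\overline X$ and $\|X'-\overline X\|_F\ge\sqrt r\,\varepsilon$.

**(b)** Every polynomial $f$ of degree at most $cn$ in the entries of the operator satisfies
$$|\mathbb Ef(\mathcal A')-\mathbb Ef(\mathcal A)|\le Cn^{-1/4}\sqrt{\operatorname{Var}f(\mathcal A)} .$$

An algorithm that certifies uniqueness must distinguish $\mathcal A$ from $\mathcal A'$. The theorem is therefore evidence, though not a proof, that $m^*$ limits all efficient certification.

## 5 Conclusions

No fixed level of the Lasserre hierarchy moves the phase transition of the nuclear norm, whereas a second convex stage does. Three questions remain open here. We do not treat levels that grow polynomially with $n$. For ranks above $n^{c_D'}$, our lower bound does not allow norm or spectral constraints on the factors. Finally, Theorem 4.3 does not locate the threshold of the multi-stage method itself.

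## Appendix A

This appendix gives two estimates for Gaussian tensors. Put $\Lambda=\max\{\log k,(M+1)/k,\|B\|\}$ and $N=\max\{k,M+1\}$. We write $x\lesssim y$ if whp $x\le\Lambda^Cy$, with $C$ depending only on $D$. For $c_D$ small enough, $x\lesssim k^{-1/2}$ implies $x=o(1)$.

A *network* is a connected graph without self-loops, with a tensor at each vertex. Each edge contracts one index of each endpoint, and the remaining indices are the *legs*. All our networks have size bounded in terms of $D$. A tensor is *light* if its Frobenius norm is $\lesssim1$. A *flattening* of a 3-tensor is the matrix obtained by separating one slot from the other two. Its *injective norm* is its norm as a trilinear form.

Extend $(G_i)$ to an $N\times N\times N$ tensor $\mathsf G$ with independent $N(0,2/k^2)$ entries. The first slot is the equation index, and the other two are the *matrix slots*. A *Gaussian vertex* is $\mathsf G$ with a deterministic matrix of norm $\lesssim1$ applied in each slot. By the standard Gaussian norm bounds, its flattenings have norm $\lesssim1$ and its injective norm is $\lesssim k^{-1/2}$.

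**Lemma A.1.** **(a)** Suppose that a network has at most one cycle, and that each vertex is light or is a 3-tensor with flattenings of norm $\lesssim1$. If some vertex is light, then the network is light.

**(b)** A cycle of $s$ Gaussian vertices, each with one leg, is light if $s\ge3$. It is also light if $s=2$ and one of its edges joins two different slots of $\mathsf G$.

**Proof.** (a) Start from a light vertex and add the others one at a time, keeping the set connected. A new 3-tensor meets the earlier vertices in one or two indices, since three would create two cycles. So it acts through a flattening. A new light vertex acts with norm at most its Frobenius norm.

(b) The squared Frobenius norm is a closed network with $2s$ vertices and $3s$ edges. By Wick's formula, its expectation is a sum over pairings of the vertices. A pairing identifies equal slots of paired vertices, and this splits the edges into closed loops. It contributes $(2/k^2)^s$ times one trace per loop, and each trace is $\lesssim N$.

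A loop of length one is an edge joining equal slots of two paired vertices. By hypothesis there is at most one such edge per pair. Hence there are at most $s+(3s-s)/2=2s$ loops, and the expectation is $\lesssim1$. Markov's inequality completes the proof. □

**Lemma A.2.** Let $\mathsf G'_e$ and $\mathsf G''_f$ be the matrix slices of $\mathsf G$ along any two slots, possibly the same and possibly transposed. Let $W$ be deterministic with $\|W\|\lesssim1$. Then $\mathsf J=\sum_{e,f}W_{ef}\,\mathsf G'_e\otimes\mathsf G''_f$ satisfies $\|\mathsf J-\mathbb E\mathsf J\|\lesssim k^{-1/2}$.

**Proof.** View $\mathsf J=\mathsf J(\mathsf G,\mathsf G)$ as a bilinear expression. Let $\tilde{\mathsf G}$ be an independent copy and put $\mathsf G_\pm=(\mathsf G\pm\tilde{\mathsf G})/\sqrt2$. Then
$$\mathsf J(\mathsf G,\mathsf G)-\mathsf J(\tilde{\mathsf G},\tilde{\mathsf G})=\mathsf J(\mathsf G_+,\mathsf G_-)+\mathsf J(\mathsf G_-,\mathsf G_+),$$
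so $\mathbb E\|\mathsf J-\mathbb E\mathsf J\|\le2\,\mathbb E\|\mathsf J(\mathsf G,\tilde{\mathsf G})\|$.

A Gaussian series $\sum g_jY_j$ of $d\times d$ matrices has expected norm at most $\sqrt{2v\log(2d)}$, where $v=\max\{\|\sum Y_jY_j^T\|,\|\sum Y_j^TY_j\|\}$ [23, Theorem 4.1.1]. Given $\mathsf G$, here $v$ is at most $2Nk^{-2}\|W\|^2$ times the largest squared norm of a flattening of $\mathsf G$. Taking expectations and applying Markov's inequality gives the result. □

## Appendix B

This appendix proves Theorem 3.1.

**Step 1: normalization.** For $i\ge1$, the $S_i^\circ$ are isotropic Gaussian vectors in dimension $k(k+1)/2$. So the Gram matrix of $S_0^\circ,\dots,S_M^\circ$ is within $\lesssim k^{-1/2}$ of $I$ in spectral norm. Also $\sum_{i\ge1}(\operatorname{tr}S_i^\circ)^2\lesssim1$. Hence $E$ exists, with a coefficient vector of norm $\lesssim1$, and
$$\|E\|_F\lesssim1,\qquad\|E\|\lesssim k^{-1/2}.$$
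The same bounds hold for $(I+E)^{1/2}-I$. Therefore $\|\mathcal G-I\|\lesssim k^{-1/2}$ and $\|\mathcal G-I\|_F\lesssim1$.

Let $S$ be the tensor with slices $S_0,\dots,S_M$, and let $K=\sum_jB_j\otimes S_j$. Expanding the substitution shows that each of $S$ and $K$ is a sum of two Gaussian vertices and a light tensor of injective norm $\lesssim k^{-1/2}$. The light part of $S$ also has norm $\lesssim k^{-1/2}$ in the two flattenings that separate a matrix slot.

The matrix $\Xi$ is a product of two such flattenings of $S$, each tensored with an identity. So its terms containing a light part have norm $\lesssim k^{-1/2}$. Its Gaussian terms have the form in Lemma A.2, and their total expectation is $(k+1)k^{-2}I$ on the indices $i,l\ge1$. Thus $\|\Xi\|\lesssim k^{-1/2}$, and Lemma 2.1 applies with $\theta\ge1$.

**Step 2: the equations.** Suppose that the $R_i$ have no terms of degree below $d$. This holds for $d=1$ by (6). Since $w=h$ to first order, the part of $\mathcal Q_l(\partial)\mathcal Q_i(\partial)e^F$ of degree $d-2$ is $q_l(\partial)f_i$. It is symmetric in $i$ and $l$, so $f$ is compatible.

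Adding a form $\varphi$ of degree $d+2$ to $\Phi$ changes $R_i$ by $-q_i(\partial)\varphi$ plus terms of higher degree. So (S.2) removes $f$, and the final $L$ satisfies all equations.

We show by induction that each family $u$, regarded as one tensor, is light. It suffices to show that $f$ is light. A term of (6) containing an earlier $u$ is a network with one cycle and a light vertex, so Lemma A.1(a) applies. The other terms involve only
$$H^0:=\nabla^2\Phi^0=\sum_j(q_j-\ell_j)S_j+2\sum_jS_jww^TS_j-\sum_j(S_jwB_j^T+B_jw^TS_j).$$

For $s\ge2$, the family $\langle S_i,(H^0)^s\rangle$ is a sum of cycles of at least three vertices $S$ or $K$. The third slot of each cycle vertex is a leg, or leads to one further vertex that acts through a flattening. Expand the vertices into Gaussian and light parts. Lemma A.1 shows that these terms are light.

What remains is
$$q_i-\ell_i-\langle S_i,H^0\rangle=\sum_j(I-\mathcal G)_{ij}(q_j-\ell_j)-2\sum_jw^TS_jS_iS_jw+2\sum_jB_j^TS_iS_jw .$$
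The first term is light because $\|\mathcal G-I\|_F\lesssim1$. The second is a cycle of length three. The third is a cycle of length two in which one edge joins a matrix slot of $S$ to the first slot of $K$. By Lemma A.1 both are light, which completes the induction.

**Step 3: the moment kernel.** Write $h=\nabla\Gamma(w)$ and $h'=\nabla\Gamma(w')$. Put
$$\psi_w(z)=e^{\langle h,z\rangle-F(h)},\qquad\hat p(z)=p(\partial_w)\psi_w(z)\big|_{w=0}.$$
For a form $p$, the polynomial $\hat p-p$ has lower degree. Moreover,
$$L(\hat p^2)=p(\partial_w)p(\partial_{w'})e^{\Theta}\big|_{w=w'=0},\qquad\Theta=F(h+h')-F(h)-F(h').\tag{7}$$

The series $F(h+h')$ is the stationary value of $\langle h+h',y\rangle-\Gamma(y)$. Substituting $y=w+w'+\xi$ gives
$$\Theta=\langle w,w'\rangle-\tfrac12\|\xi\|^2-\Psi\qquad\text{at }\ \xi=-\nabla_\xi\Psi,$$
where
$$\Psi=\Phi(w+w'+\xi)-\Phi(w)-\Phi(w')-\langle\nabla\Phi(w),w'+\xi\rangle-\langle\nabla\Phi(w'),w+\xi\rangle .$$
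Let $\Phi_j$ be the part of $\Phi$ of degree $j$. Then $\Psi$ consists of those multilinear terms of the $\Phi_j(w+w'+\xi)$ in which neither $w$ nor $w'$ occurs $j-1$ or more times.

Solve for $\xi$ by iteration. This writes $\Theta-\langle w,w'\rangle$ as a combination of trees with nodes $\Phi_j$ and legs carrying $w$ or $w'$. No node $\Phi_j$ has $j-1$ legs of the same kind. Up to degree $2D$, the number of trees and their coefficients are bounded in terms of $D$.

Now expand each node. It becomes one vertex $K$, or two vertices $S$ joined through their first slots, or a vertex $S$ joined through its first slot to a light *coefficient vertex* $u$. Call a vertex $S$ or $K$ with two legs a *cherry*. Call it *split* if it has one leg of each kind.

A vertex $K$ never has two legs of the same kind. So every tree has at least two vertices, and every cherry $K$ is split. A cherry $S$ that is not split produces a factor $q_i(w)$ or $q_i(w')$. Let $\mathcal I$ be the ideal generated by all $q_i(w)$ and $q_i(w')$. Modulo $\mathcal I$, only trees whose cherries are all split remain.

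**Step 4: the remaining trees are small.** Regard a tree as a matrix whose inputs are its $w'$-legs and whose outputs are its $w$-legs. We claim that, modulo $\mathcal I$, its norm is $\lesssim k^{-1/2}$. Expand each $S$ and $K$ into Gaussian and light parts. All these parts have injective norm $\lesssim k^{-1/2}$.

*Case 1: there is no cherry.* Then all leaves are coefficient vertices. The neighbor $v$ of a leaf is a part of $S$ and has at most one leg. Each of its other slots leads to a subtree containing a leaf, and that subtree is light by Lemma A.1(a). Contracting two slots of $v$ with light tensors gives Frobenius norm $\lesssim k^{-1/2}$. A third light tensor preserves this bound.

*Case 2: there are a cherry $v$ and a light vertex other than $v$.* The rest of the tree is a light tensor $Y$. The matrix is $\sum_ev_e\otimes Y_e$, where $e$ runs over the joining edge. The norm of a block matrix is at most the Euclidean norm of the array of its block norms. So the norm is at most $\|Y\|_F$ times the injective norm of $v$.

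*Case 3: neither case occurs.* There is then no coefficient vertex. So there are at least two cherries, and all vertices are Gaussian.

Cutting an edge produces a *branch*, whose root is the cut index. A branch has norm $\lesssim1$ whether its root is declared an input or an output. Indeed, if the root is an input, orient all edges away from it. Every vertex then has an input and an output, because cherries are split. So the branch is a product of flattenings tensored with identities. The other case is symmetric. Treating all legs as outputs shows in the same way that a branch has Frobenius norm $\lesssim\sqrt k$.

Choose a cherry $v_1$ and its neighbor $v_2$. Declare one of the two other slots of $v_2$ an input and one an output, consistently with any legs there. This is possible because $v_2$ is split if it has two legs. The tree now factors into at most two branches, deterministic matrices of norm $\lesssim1$, and a matrix $\mathsf J$ as in Lemma A.2. So we may replace $\mathsf J$ by $\mathbb E\mathsf J$.

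If the edge $v_1v_2$ joins different slots, then $\|\mathbb E\mathsf J\|_F\le2N\|W\|/k^2\lesssim1/k$. If it joins equal slots, then $\mathbb E\mathsf J$ is $2k^{-2}\operatorname{tr}W$ times two Kronecker deltas, and this scalar is $\lesssim1/k$ in absolute value. When the deltas join inputs to outputs, we are done.

Otherwise the tree becomes this scalar times a tensor product of two factors. Each factor is a branch or a deterministic matrix joining two legs, and has Frobenius norm $\lesssim\sqrt k$. If one factor is a branch, its norm is $\lesssim1$ and the claim follows.

If neither factor is a branch, at least one delta joins matrix slots. That factor is $\|w\|^2$ or $\|w'\|^2$. Since $\|w\|^2=\sqrt k\,q_0(w)-w^TEw$, we may replace it modulo $\mathcal I$ by a light factor. This proves the claim.

**Step 5: positivity.** For harmonic $p$, the functional $p(\partial_w)p(\partial_{w'})|_0$ vanishes on $\mathcal I$. Expand the exponential in (7). The series $e^{\langle w,w'\rangle}$ contributes $\|p\|^2$. Every other term is a tensor product of identity matrices and at least one matrix of norm $\lesssim k^{-1/2}$. Hence
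$$L(\hat p^2)=(1+o(1))\|p\|^2$$
uniformly over harmonic $p$ of degree at most $D$. By Lemma 2.2, $L$ is a pseudoexpectation. Undoing the substitution (S.0) proves Theorem 3.1. □

## Appendix C

This appendix proves the results of Section 4. Let
$$\mathcal T_0=\{Y\overline Q^T+\overline PY'^T:\ \overline P^TY=0,\ \overline Q^TY'=0\}.$$
Decompose a matrix orthogonally as $H=H_1+H_0+H_\perp$, where $H_1=\overline P\,\overline P^TH\overline Q\,\overline Q^T$ and $H_0\in\mathcal T_0$. The subgradient inequality for the nuclear norm reads
$$\|\overline X+H\|_*\ge\|\overline X\|_*+\langle\overline W,H\rangle+\|H_\perp\|_* .\tag{8}$$
Put $\alpha^2=r(n_1+n_2)/m^*$ and $\beta^2=r\nu^2/m^*$. Then $\alpha^2+\beta^2=1$ and $1/2\le\beta^2\le2/3$.

**Lemma C.1.** Let $r=o(n)$, fix $0<\gamma<\sqrt\tau$, and let $m\ge\tau m^*$. Whp every $H\in\ker\mathcal A$ satisfies
$$\gamma\|H\|_F\le\alpha\|H_0\|_F+\beta\|H_\perp\|_*/\sqrt r .$$

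**Proof.** Let $g$ be a standard Gaussian matrix. For a unit matrix $H$ violating the inequality,
$$\langle g,H\rangle\le\|g_1\|_F+\gamma\sqrt{m^*}\max\Big\{\frac{\|g_0\|_F}{\sqrt{r(n_1+n_2)}},\frac{\|g_\perp\|}{\nu}\Big\}.$$
So the set of such $H$ has Gaussian width at most $(\gamma+o(1))\sqrt{m^*}$. By Gordon's theorem [9], $\ker\mathcal A$ misses a subset of the sphere of width at most $\sqrt m-1-s$ with probability at least $1-e^{-s^2/2}$. □

**Proof of Theorem 4.1(a).** Let $H\in\ker\mathcal A$ and $\|\overline X+H\|_*\le\|\overline X\|_*$. By (8), $\|H_\perp\|_*\le\sqrt r\|H_1\|_F$. Lemma C.1 with $\gamma>1$ and the Cauchy–Schwarz inequality give $H=0$. □

**Proof of Theorem 4.1(b).** Deleting equations preserves the conclusion, so we take $m=\lfloor(1-\eta)m^*\rfloor$. Let $d_0=\dim\mathcal T_0=r(n_1+n_2-2r)$. For large $n$, we have $m\ge\frac32d_0$ and $m-d_0\le(1-\eta)r\nu^2$. We use the standard bound that whp
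$$\|\mathcal AY\|\le C\sqrt m\,\|Y\|_F\quad\text{whenever }\operatorname{rank}Y\le2r.\tag{9}$$

*Step 1: shrinking the true solution.* Let $H=Y\overline Q^T+\overline PY'^T$ minimize $\|\mathcal A(\overline W-H)\|$ over $\mathcal T_0$. The vector $\mathcal A\overline W\sim N(0,rI)$ is independent of $\mathcal A|_{\mathcal T_0}$. So whp
$$\|\mathcal A(\overline W-H)\|^2=(1+o(1))\,r(m-d_0),\qquad\|H\|_F\le C\sqrt r .$$
Define the skew-symmetric matrices
$$T_1=Y\Sigma^{-1}\overline P^T-\overline P\Sigma^{-1}Y^T,\qquad T_2=Y'\Sigma^{-1}\overline Q^T-\overline Q\Sigma^{-1}Y'^T .$$
Their norms are at most $C\sqrt r/\sigma_r$. Put
$$U_0=e^{\varepsilon T_1}\overline P(\Sigma-\varepsilon I)^{1/2},\qquad V_0=e^{\varepsilon T_2}\overline Q(\Sigma-\varepsilon I)^{1/2}.$$

Taylor's formula gives $U_0V_0^T=\overline X-\varepsilon(\overline W-H)+\Delta$. Here $\operatorname{rank}\Delta\le2r$ and
$$\|\Delta\|_F\le C\varepsilon^2r^{3/2}\kappa/\sigma_r=Cc_0\eta\varepsilon\sqrt r .$$
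By (9), for small $c_0$ the residual $y=\mathcal A(\overline X-U_0V_0^T)$ satisfies
$$\|y\|\le(1-\eta/4)\,\varepsilon r\nu .\tag{10}$$

*Step 2: the unused randomness.* Choose subspaces $\mathcal E_1$ and $\mathcal E_2$ of dimension $2r$ that contain the columns of $(\overline P,Y)$ and $(\overline Q,Y')$, respectively. They depend only on the matrices $A_i\overline Q$ and $\overline P^TA_i$.

Let $A_i'$ be the compression of $A_i$ to $\mathcal E_1^\perp\times\mathcal E_2^\perp$. Given these subspaces and all $A_i-A_i'$, the $A_i'$ are independent standard Gaussian matrices, and $y$ is known. Rotate the equations so that $y=\|y\|e_m$. This preserves the conditional law of the $A_i'$.

*Step 3: absorbing the residual.* Reveal $A_m'$, with singular triples $(s_j,u_j,v_j)$. By the Marchenko–Pastur law, there is $\delta=\delta(\eta,C_0)\in(0,1/4]$ such that whp $s_j\ge(1-\eta/8)\nu$ for $j\le\delta n$. Put
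$$k=\lfloor\delta n/r\rfloor-1,\qquad k'=r(k+1),\qquad\lambda=\|y\|/(t\varepsilon r).$$
By (10), $\lambda\le s_{k'}$. For $j\le k'$ define
$$v_j'=(\lambda/s_j)v_j+(1-\lambda^2/s_j^2)^{1/2}v_{j+k'} .$$
These vectors are orthonormal, and $u_i^TA_mv_j'=\lambda\delta_{ij}$ for $i,j\le k'$.

Group the $u_j$ into matrices $J_1,\dots,J_r$ with $k+1$ columns each. Group the $v_j'$ into $J_1',\dots,J_r'$ in the same way. Set
$$Z=k^{-1/2}[J_1z,\dots,J_rz],\qquad Z'=k^{-1/2}[J_1'z,\dots,J_r'z],$$
$$U=U_0+\sqrt{t\varepsilon}\,Z,\qquad V=V_0+\sqrt{t\varepsilon}\,Z'.$$
Restrict $z$ to a hyperplane on which the linear form $\langle A_m,U_0Z'^T+ZV_0^T\rangle$ vanishes. Identify this hyperplane isometrically with $\mathbb R^k$, and restrict $J_s,J_s'$ accordingly.

*Step 4: reduction to Theorem 3.1.* As polynomial identities in $z$,
$$U^TU=V^TV=\Sigma-\varepsilon I+t\varepsilon(\|z\|^2/k)I,$$
$$\langle A_m,UV^T-\overline X\rangle=\|y\|\,(\|z\|^2/k-1),$$
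$$\langle A_i,UV^T-\overline X\rangle=t\varepsilon\sqrt{r/2}\,\big(z^TG_iz-(Bz)_i\big)\qquad(i<m).$$
Here $G_i=\sqrt{2/r}\,k^{-1}\sum_sJ_s^TA_iJ_s'$. Given the revealed data, the $G_i$ have independent $N(0,2/k^2)$ entries.

The matrix $B$ comes from the terms $\langle A_i,U_0Z'^T+ZV_0^T\rangle$, so it is determined by the revealed data. By (9), whp
$$\|B\|\le C\sqrt{m\sigma_1/(k\varepsilon)}\le C'(r\kappa)^{3/2},\qquad m/k\le C'r^2 ,$$
where $C'$ depends only on $\eta$ and $C_0$. For small $c_D'$, Theorem 3.1 therefore applies conditionally, with $M=m-1$.

Push its pseudoexpectation forward by the affine map $z\mapsto(U,V)$. The result has level $D$ and satisfies the required equations. Finally, $\overline P^TZ=0$ and $\overline Q^TZ'=0$, so
$$\langle\overline W,UV^T\rangle=\langle\overline W,U_0V_0^T\rangle\le\|\overline X\|_*-r\varepsilon .$$
This gives $\|X_L-\overline X\|_F\ge\sqrt r\,\varepsilon$. □

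**Proof of Theorem 4.2.** By [1, Theorem 7.1], whp $\ker\mathcal A$ meets the closed descent cone only at $0$ if $m\ge(1+\eta)m_{\rm nuc}$, and meets it nontrivially if $m\le(1-\eta)m_{\rm nuc}$. In the first case level $D$ succeeds by (3).

In the second case the kernel meets the interior of the cone, because a random subspace merely touches a convex cone with probability zero. Hence $v_*<\|\overline X\|_*$. For $r\ge2D-1$, apply Theorem 2.1. For smaller $r$, the proof of Theorem 4.1(a) shows that $m_{\rm nuc}\le(1+o(1))m^*$. So Theorem 4.1(b) applies with $\eta/2$ in place of $\eta$. □

**Proof of Theorem 4.3.** Use Lemma C.1 with $\tau=\gamma=1-\eta_0$. For $H=X^1-\overline X$, put
$$e=\|H\|_F,\quad x=\|H_1\|_F,\quad y=\|H_0\|_F,\quad f=\|H_\perp\|_F,\quad s=\|H_\perp\|_*/\sqrt r .$$
By (8), $s\le x$. Hence
$$(1-\eta_0)e\le\alpha y+\beta s\le\alpha y+\beta x\le\sqrt{x^2+y^2}\le e .$$
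It follows that $f\le\sqrt{2\eta_0}\,e$, $x-s\le\sqrt2\,\eta_0e$ and $y\ge e/4$. Write $H_0=Y\overline Q^T+\overline PY'^T$. By symmetry we may assume $\|Y\|_F^2\ge e^2/32$, and we may assume $e>0$.

Let $\Pi$ project onto the orthogonal complement of the range of $Y$, and let $W_\perp$ be the polar factor of $\Pi H_\perp$. For $a_1^2+a_2^2=1$, the matrix $a_1\overline W+a_2Y\overline Q^T/\|Y\|_F+W_\perp$ has norm at most one. Pair it with $X^1$ and optimize over $a_1,a_2$. With $\mu=\langle\overline W,X^1\rangle$, this gives
$$\sqrt{\mu^2+\|Y\|_F^2}+\|\Pi H_\perp\|_*\le\|X^1\|_*\le\|\overline X\|_* .$$
Now $\mu\ge\|\overline X\|_*-\sqrt r\,x$ and $\|\Pi H_\perp\|_*\ge\sqrt r\,(s-f)$. Therefore
$$\|Y\|_F^2\le2\|\overline X\|_*\sqrt r\,(x-s+f)\le4\sqrt{r\eta_0}\,\|\overline X\|_*\,e .$$
So $e\le128\sqrt{r\eta_0}\,\|\overline X\|_*\le\sigma_r/10$.

Let $\chi$ equal $0$ on $[0,\sigma_r/4]$, equal $1$ on $[3\sigma_r/4,\infty)$, and be linear in between. Applying $\chi$ to the singular values sends $X^1$ to $W^1$ and $\overline X$ to $\overline W$. This map is $(2/\sigma_r)$-Lipschitz in Frobenius norm, so $\|W^1-\overline W\|_F\le1/5$.

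For $H=X^2-\overline X$, optimality and (8) give
$$\|H_\perp\|_*\le\langle W^1-\overline W,H\rangle\le\|H\|_F/5 .$$
Lemma C.1 yields $(1-\eta_0)\|H\|_F\le(\alpha+\beta/5)\|H\|_F\le0.88\|H\|_F$. Hence $H=0$. □

**Proof of Theorem 4.4.** Again we may take $m=\lfloor(1-\eta)m^*\rfloor$. Use the construction in the proof of Theorem 4.1(b) with $t=1$. Condition on the revealed data and on all components of the $A_i'$ orthogonal to those defining $G=(G_i)$. Then $\mathcal A$ is an affine function of $G$.

If the bounds on $\|y\|$, $s_{k'}$ or $\|B\|$ fail, put $\mathcal A'=\mathcal A$. Otherwise draw $z$ uniformly from the sphere of radius $\sqrt k$, and resample $G$ conditionally on (4). Then $X'=U(z)V(z)^T$ has property (a).

For (b), let $z'$ be an independent copy of $z$. Put
$$a=Bz/\sqrt2,\qquad a'=Bz'/\sqrt2,\qquad\rho=(\langle z,z'\rangle/k)^2 .$$
The Hermite component of degree $j$ of the resampled law has squared norm $\mathbb E[\rho^j\chi_j]$, where by Mehler's formula
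$$\sum_j\chi_j\zeta^j=(1-\zeta^2)^{-M/2}\exp\frac{2\zeta\langle a,a'\rangle-\zeta^2(\|a\|^2+\|a'\|^2)}{2(1-\zeta^2)} .$$
Here $M$, $\|a\|^2$ and $\|a'\|^2$ are at most $Ck$. Cauchy's estimate on the circle $|\zeta|=\sqrt{j/k}\le1/2$ gives
$$|\chi_j|\le(k/j)^{j/2}\exp\big(Cj+C\sqrt{j/k}\,|\langle a,a'\rangle|\big).$$

The variable $\langle a,a'\rangle$ is sub-Gaussian with variance proxy $Ck$, so $\mathbb E\chi_j^2\le(Ck/j)^j$. Also $\mathbb E\rho^{2j}\le(4j/k)^{2j}$. Thus $\mathbb E[\rho^j\chi_j]\le(Cj/k)^{j/2}$. For small $c$, the sum of these terms over $1\le j\le cn$ is $O(n^{-1/2})$.

The Cauchy–Schwarz inequality now gives (b) conditionally. Averaging and using the law of total variance completes the proof. □
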